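\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\co{\colon\thinspace}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\DeclareMathOperator{\Ham}{Ham}

\begin{document}

\title{Surface bundles and symplectic branched covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed oriented smooth $4$--manifold has a $5$--fold branched cover that is a surface bundle over a surface, and hence is symplectic. The symplectic form can be taken to represent the pullback of any given class of positive square. Along the way we show that a map between closed oriented $4$--manifolds is homotopic to a branched cover whenever it has degree at least five and is onto on fundamental groups.
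\end{abstract}

\maketitle

\section{Introduction}

Sakuma \cite{Sakuma} showed that every closed oriented $3$--manifold has a double branched cover that fibers over the circle. In dimension four, symplectic structures play a role much like that of fibrations, and they are strongly obstructed. For example, $\#^3\C P^2$ is almost complex and has a class of positive square, but by Taubes' work \cite{Taubes} it is not symplectic, and it has no covering spaces to pass to. Our first result says that all such obstructions disappear in a branched cover of small degree.

\begin{theorem}\label{main}
Let $X$ be a closed oriented smooth $4$--manifold and let $d\geq 5$. There is a $d$--fold simple branched cover $p\co Z\to X$, branched over a smoothly embedded surface, such that $Z$ is a surface bundle over a surface with base and fiber of genus at least two. In particular, $Z$ is symplectic and aspherical.
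\end{theorem}

Throughout the paper, closed $4$--manifolds are smooth, connected and oriented. Surface bundles have oriented base and fiber.

\begin{remark}
Our starting point is the paper of Conway and Etnyre \cite{ConwayEtnyre}. They show that any contact manifold is reached from the standard sphere by attaching and removing Weinstein handles, and that any contact manifold has a symplectic cap. The topology of the cap is not prescribed, so one is left asking which closed manifolds can be assembled symplectically. For closed $4$--manifolds, the counterpart of their surgery theorem is Baykur's decomposition into two Stein domains \cite{Baykur}. One of the two domains has the wrong orientation, and so is not a cap for the other. Theorem~\ref{main} is proved by eliminating the handles of both domains in a branched cover.
\end{remark}

We can also prescribe the symplectic class.

\begin{theorem}\label{class}
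If $a\in H^2(X;\R)$ satisfies $a^2>0$, then the cover in Theorem~\ref{main} can be chosen so that $p^*a$ is represented by a symplectic form that is positive on the fibers.
\end{theorem}

\begin{remark}
To our knowledge, the question of whether $4$--manifolds become symplectic in branched covers goes back to Eliashberg's discussion of the existence problem in \cite[Section~6]{Eliashberg}. The closest earlier result we know is due to Fine and Panov \cite{FinePanov}. They show that every closed oriented manifold of even dimension receives a map of positive degree from a symplectic manifold. Their maps are not shown to be branched covers, and their degree is not controlled.

Our covers are irregular, and the branch surface may be disconnected or non-orientable. We do not prove anything about cyclic covers.
\end{remark}

Another basic fact in dimension three is Edmonds' theorem \cite{Edmonds}: a map of degree at least three between closed oriented $3$--manifolds that is onto on fundamental groups is homotopic to a branched cover. The topological input to the results above is the corresponding statement in dimension four.

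\begin{theorem}\label{deform}
Let $f\co M\to X$ be a map of degree $d\geq 5$ between closed $4$--manifolds, and suppose that $f_*\co\pi_1(M)\to\pi_1(X)$ is onto. Then $f$ is homotopic to a simple branched cover whose branch set is a smoothly embedded surface. The same holds for $d=4$ if the branch surface is allowed transverse double points.
\end{theorem}

\begin{remark}
For $X=S^4$ this is the theorem of Piergallini \cite{Piergallini} and Iori and Piergallini \cite{IoriPiergallini}. Piergallini and Zuddas \cite{PZ2} determined which $4$--manifolds are branched covers of connected sums of copies of $\pm\C P^2$, of $S^2\times S^2$, or of $S^1\times S^3$. (In particular they obtain covers $T^4\to\#^3(S^2\times S^2)$, contrary to an earlier claim in \cite{PankkaSouto}.) We also recall work of Bais, Piergallini and Zuddas \cite{BPZ} on targets with no $1$-- or $3$--handles. Theorem~\ref{deform} allows an arbitrary target and prescribes the homotopy class. The proof proceeds one handle at a time, in the spirit of \cite{Edmonds}, and its last step relies on the extension theorem of Piergallini and Zuddas \cite{PZ1}.
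\end{remark}

Since the hypotheses of Theorem~\ref{deform} are homotopy theoretic, a single bundle serves for all smooth structures at once.

\begin{cor}\label{allsmooth}
The bundle $Z$ in Theorem~\ref{main} can be chosen to be a $d$--fold simple branched cover of every closed $4$--manifold homotopy equivalent to $X$.
\end{cor}

Theorem~\ref{main} also holds for $d=4$ with an immersed branch surface, by the same proof. It fails for $d=2$, by the cup product argument of \cite{BE78}. Indeed, the deck involution of a double branched cover of $S^4$ acts by $-1$ on $H^1$ and $H^2$ with rational coefficients, so all products of degree one classes vanish. In a bundle as in Theorem~\ref{main}, the dual of the fiber is such a product. It is non-zero because it pairs non-trivially with the vertical Euler class. This leaves the following.

\begin{question}
Does Theorem~\ref{main} hold for $d=3$? Which closed $4$--manifolds have a symplectic cyclic branched cover?
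\end{question}

\section{Background}

\subsection{Branched covers}
Let $N'$ and $N$ be compact oriented manifolds of the same dimension. A smooth map $p\co N'\to N$ is a \emph{$d$--fold simple branched cover} if there is a properly embedded submanifold $B\subset N$ of codimension two, the \emph{branch set}, with the following properties.
\begin{enumerate}
\item Over $N-B$, the map $p$ is an orientation preserving $d$--fold covering.
\item Each point of $B$ has $d-1$ preimages. At one of them $p$ is modeled on $(z,t)\mapsto(z^2,t)$, where $z\in\C$, and at the others it is a local diffeomorphism.
\end{enumerate}
We take $p$ to be a product near the boundary, and we do not require $N'$ to be connected. The cover is determined by its monodromy $\pi_1(N-B)\to S_d$, which sends meridians of $B$ to transpositions. In dimension four, a \emph{nodal} cover is one in which $B$ may also have transverse double points, the two local branches carrying disjoint transpositions.

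We need to extend branched covers from spheres to balls. The first two parts of the next theorem are classical, and the third is Theorem~6.3 of \cite{BE79}.

\begin{theorem}[Clebsch, Hurwitz; Berstein and Edmonds 1979, \cite{BE79}]\label{low}
\leavevmode
\begin{enumerate}
\item Let $C$ be a compact connected oriented surface with non-empty boundary. Any orientation preserving covering $\partial C\to S^1$ of degree at least $2$ extends to a simple branched cover $C\to D^2$.
\item Any simple branched cover of $S^2$, connected or not, is the boundary of some simple branched cover of $B^3$.
\item Let $C$ be a compact connected oriented $3$--manifold with connected boundary. Any simple branched cover $\partial C\to S^2$ of degree at least $3$ extends to a simple branched cover $C\to B^3$.
\end{enumerate}
\end{theorem}

A properly embedded surface in $B^4$ is \emph{ribbon} if, after isotopy, the radius restricts to a Morse function on it with no interior local maxima. A simple branched cover of $S^3$ is \emph{ribbon fillable} if it is the boundary of a simple branched cover of $B^4$ whose branch set is ribbon.

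\begin{theorem}[Piergallini and Zuddas 2019, \cite{PZ1}]\label{PZ}
Let $W$ be a compact connected oriented $4$--manifold with connected boundary, and let $b\co\partial W\to S^3$ be a ribbon fillable simple branched cover of degree $d$. If $d\geq5$, then $b$ extends to a simple branched cover $W\to B^4$. If $d=4$, then it extends to a nodal one.
\end{theorem}

\begin{remark}
This is stated in \cite{PZ1} for PL maps with locally flat branch set. In dimension four such a surface can be smoothed, and a PL homeomorphism between smooth manifolds is isotopic to a diffeomorphism. So we may use it in the smooth category.
\end{remark}

We also recall Hopf's theorem on the geometric degree, in the case that we need.

\begin{theorem}[Hopf; see Epstein 1966, \cite{Epstein}]\label{hopf}
Let $f\co M\to X$ be a map of degree $d>0$ between closed $4$--manifolds that is onto on fundamental groups. After a homotopy, $f$ is an orientation preserving $d$--fold covering over some ball in $X$.
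\end{theorem}

\subsection{Stein decompositions}
An \emph{achiral Lefschetz fibration} is defined like a Lefschetz fibration, except that the complex charts at the critical points may reverse orientation. The monodromy about a critical value is then a right- or left-handed Dehn twist.

\begin{theorem}[Baykur 2006, \cite{Baykur}]\label{baykur}
Every closed $4$--manifold can be written as $X=X_+\cup X_-$, where $X_+$ and $-X_-$ are Stein domains. They carry Lefschetz fibrations over the disk, whose fibers have boundary, and which induce the same open book on $\partial X_+=-\partial X_-$.
\end{theorem}

The following consequence is in essence the construction of Etnyre and Fuller \cite{EtnyreFuller}.

\begin{cor}\label{achiral}
Every closed $4$--manifold $X$ contains a link $K$ with a neighborhood $K\times B^3$ whose complement $X^\circ$ has an achiral Lefschetz fibration $X^\circ\to S^2$. Its fiber $P$ is connected, and on $\partial X^\circ=K\times S^2$ it is the projection.
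\end{cor}

\begin{proof}
Let $K$ be the binding and $P$ the page of the open book in Theorem~\ref{baykur}. The boundary of each of $X_\pm$ is the union of the mapping torus of $P$ and a copy of $K\times D^2$. Gluing the two pieces along the mapping tori alone gives an achiral Lefschetz fibration over $S^2$. We recover $X$ by inserting $K\times D^2\times[-1,1]\cong K\times B^3$ between the two copies of $K\times D^2$.
\end{proof}

\subsection{Commutators}
We use two perfectness theorems.

\begin{theorem}[Powell 1978, \cite{Powell}; see \cite{Korkmaz}]\label{powell}
Let $Q$ be a compact connected oriented surface of genus at least $3$, possibly with boundary. The mapping class group of $Q$ relative to its boundary is perfect.
\end{theorem}

\begin{theorem}[Banyaga 1978, \cite{Banyaga}]\label{banyaga}
The group $\Ham(F)$ of Hamiltonian diffeomorphisms of a closed connected symplectic manifold $F$ is perfect.
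\end{theorem}

When $F$ is a surface of genus at least two, $\Ham(F)$ is also simply connected. Indeed, its fundamental group injects into that of the iden\-ti\-ty component of the symplectomorphism group, which is contractible by Moser's argument and \cite{EarleEells}.

\section{Deforming maps to branched covers}

\subsection{Extending over the ball}
Theorem~\ref{PZ} has a hypothesis on the boundary cover, and we first show that it can be dropped in the situation of interest to us.

\begin{lemma}\label{bounds}
Let $V$ be a compact oriented $4$--manifold with $\partial V=S^3$. The restriction to $S^3$ of any simple branched cover of $V$ is the boundary of a simple branched cover of $B^4$.
\end{lemma}

\begin{proof}
We use a classifying space of the kind introduced by Brand \cite{Brand}. Let $G=O(2)\times S_{d-2}$. The map $z\mapsto z^2$ of the unit disk is equivariant for the homomorphism $O(2)\to O(2)$ that squares rotations and fixes complex conjugation. Let $E\to BG$ be the disk bundle associated to this homomorphism. Its circle bundle $\partial E$ has a natural $d$--fold cover: the disjoint union of the fiberwise double cover and the $(d-2)$--fold cover coming from $BS_{d-2}$. Use the classifying map $\partial E\to BS_d$ to form the connected space
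\[
\mathcal{B}=BS_d\cup E.
\]
A $d$--fold simple branched cover of a compact manifold $N$ gives a map $N\to\mathcal B$. Here a tubular neighborhood of the branch set goes to $E$ and its complement goes to $BS_d$. Conversely, a map $N\to\mathcal B$ that is transverse to the zero section of $E$ gives a simple branched cover. Both constructions can be done relative to the boundary. So a map $\partial N\to\mathcal B$ extends over $N$ if and only if the corresponding branched cover does.

Every permutation is a product of transpositions, so every covering of $S^1$ extends over $D^2$. Thus $\pi_1(\mathcal B)=0$. By Theorem~\ref{low}(2) we also have $\pi_2(\mathcal B)=0$, and therefore the Hurewicz map $\pi_3(\mathcal B)\to H_3(\mathcal B)$ is an isomorphism. The map $S^3\to\mathcal B$ given by our cover extends over $V$, so it is null-homologous. Hence it is null-homotopic.
\end{proof}

\begin{lemma}\label{extend}
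Theorem~\ref{PZ} remains true if ``ribbon fillable'' is replaced by the assumption that $b$ is the boundary of some simple branched cover of $B^4$.
\end{lemma}

\begin{proof}
Let $B\subset B^4$ be the branch set of such a cover, and make the radius a Morse function on $B$. By general position, each local maximum can be joined to $S^3$ by an arc along which the radius increases and whose interior misses $B$. Push the maxima out along these arcs. We may then write $B^4$ as the union of a smaller ball $B'$ and a collar, so that $B\cap B'$ is ribbon and the only critical points in the collar are the maxima.

Let $C$ be the part of the cover lying over the collar. Its outer boundary is $\partial W$. As we move inward, each maximum gives birth to an unknotted component of the branch link, and this adds a $1$--handle to the cover. So $C$ is an oriented manifold obtained from $\partial W\times[0,1]$ by attaching $1$--handles. We can therefore embed $C$ in $W$ as the union of a collar and neighborhoods of disjoint arcs.

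The closure $W'$ of the complement of $C$ is connected and has connected boundary. The cover $\partial W'\to\partial B'$ is ribbon fillable, so Theorem~\ref{PZ} extends it to $W'\to B'$. Together with the cover on $C$ this gives the required extension of $b$.
\end{proof}

\subsection{Tubing}\label{tubing}
Fix $k\in\{1,2,3\}$, and let $X_k$ be a $4$--dimensional handlebody with handles of index at most $k$. Let $g\co M_k\to X_k$ be a map of compact oriented $4$--manifolds that is a simple branched cover near the boundary and takes the interior to the interior. We write a $k$--handle as $D^k\times\Delta$, where $\Delta$ is its co-core, a disk of dimension $4-k$.

After an isotopy, each belt sphere $\partial\Delta$ is transverse to the branch set. After a homotopy relative to the boundary, $g$ is transverse to each co-core. Set $C=g^{-1}(\Delta)$. If we make the handles thinner and adjust $g$ by a small homotopy, then
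\[
g^{-1}(D^k\times\Delta)=D^k\times C \quad\text{and}\quad g=\mathrm{id}\times g|_C \text{ on } D^k\times C.
\]
We say that $g$ is in \emph{product position}, and we restore this position after each modification below. Removing the $k$--handles and their preimages leaves a map $M_{k-1}\to X_{k-1}$.

\begin{lemma}\label{tube}
Let $v\in\partial D^k$, and let $x_0$ and $x_1$ be interior points of two different components of $C$. Suppose there is a path $\gamma$ in $M_{k-1}$ from $(v,x_0)$ to $(v,x_1)$ whose image is homotopic in $X_{k-1}$, relative to its endpoints, to a path in $\{v\}\times\Delta$. Then $g$ is homotopic, relative to the boundary, to a map for which these two components are replaced by their connected sum. The other components of the preimages of the co-cores do not change. The homotopy can be supported away from any given graph in the interior of $M_{k-1}$.
\end{lemma}

\begin{proof}
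By general position we may take $\gamma$ to be an embedded arc that misses the graph and meets $\partial M_{k-1}$ only at its ends. Extend the coordinates on the handle to a slightly larger set $(1+\epsilon)D^k\times\Delta$, and assume that $v$ is the first basis vector. After a homotopy supported near $\gamma$, with values in $X_{k-1}$, the map $g$ sends $\gamma$ into $[1,1+\epsilon)v\times\mathrm{int}\,\Delta$. This creates no new preimages of co-cores.

Extend $\gamma$ by radial segments to an arc $\widehat\gamma$ from $x_0$ to $x_1$. Near $\widehat\gamma$, write the first $k$ coordinates of $g$ as $(u_1,u')$, with $u'\in\R^{k-1}$. Along $\widehat\gamma$ we have $u'=0$, and $u_1>0$ except at the endpoints. Along the radial segments, $du'$ is onto on the normal bundle of the arc. This bundle has rank three, and the space of $(k-1)$--frames in $\R^3$ is connected. So we can perturb $u'$ near $\gamma$, keeping it zero on $\widehat\gamma$, to make it a submersion along all of $\widehat\gamma$.

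Near the arc, $A=\{u'=0\}$ is now a manifold of dimension $5-k$, and $C$ is the boundary of $A_-=A\cap\{u_1\leq0\}$. The arc $\widehat\gamma$ lies in $A$ and meets $A_-$ only at its ends. Decrease $u_1$ in a small neighborhood of $\widehat\gamma$ so that $A_-$ gains a $1$--handle with core $\widehat\gamma$. This is a homotopy of $g$, and it changes $C$ by a $0$--surgery at $x_0$ and $x_1$.
\end{proof}

When $k=2$ or $3$, the manifold $M_{k-1}$ is connected if $M_k$ is, since $C$ has codimension at least two. If moreover $\pi_1(M_{k-1})\to\pi_1(X_{k-1})$ is onto, then the lemma applies to any two components of $C$. To see this, take any path from $(v,x_0)$ to $(v,x_1)$ and correct it by a loop.

We will also use the following observation. Suppose $g|_{\partial C}$ extends to a simple branched cover $C\to\Delta$. Since $\Delta$ is a disk, this extension is homotopic to $g|_C$ relative to $\partial C$. Take the product of this homotopy with $D^k$, and extend it over $M_{k-1}$ using a collar. The result is a homotopy of $g$, relative to $\partial M_k$, to a map that is a simple branched cover over the handle. We call this \emph{straightening} $g$ over the handle.

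\subsection{Constructing the homotopy}

\begin{proof}[Proof of Theorem~\ref{deform}]
Choose a handle decomposition of $X$ with one $0$--handle, one $4$--handle, and at least one $2$--handle. Let $X_k$ be the union of the handles of index at most $k$. We make $f$ a branched cover over the handles in order of decreasing index, using the notation of Section~\ref{tubing}. By Theorem~\ref{hopf}, we may assume that $f$ is a $d$--fold covering over the $4$--handle. This leaves a map $M_3\to X_3$ that is onto on fundamental groups.

\smallskip
\noindent\emph{The $3$--handles.} Put $f$ in product position. The co-cores and their preimages have codimension three, so $\pi_1(M_2)\to\pi_1(X_2)$ is onto. The preimage $C$ of a co-core is an oriented $1$--manifold with $d$ boundary points over each end of the co-core. The points over one end are all positive and those over the other are all negative. So $C$ consists of $d$ arcs, each joining the two ends, and some circles. Use Lemma~\ref{tube} to absorb the circles into the arcs. Then $f|_{\partial C}$ extends to a covering of the co-core, and we straighten $f$ over each $3$--handle. We are left with a map $M_2\to X_2$ that is a covering on the boundary and is onto on fundamental groups.

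\smallskip
\noindent\emph{The $2$--handles.} The group $\pi_1(X_1)$ is free and surjects onto $\pi_1(X_2)$. Choose an embedded wedge of circles $\Gamma$ in the interior of $M_2$ whose loops map to the images in $\pi_1(X_2)$ of a basis of $\pi_1(X_1)$. After a homotopy supported near $\Gamma$, the map $f$ sends $\Gamma$ into the interior of $X_1$ and sends its loops to this basis. Now put $f$ in product position without changing it on $\Gamma$. Then $\Gamma\subset M_1$, so $\pi_1(M_1)\to\pi_1(X_1)$ is onto.

We apply Lemma~\ref{tube} repeatedly, always away from $\Gamma$ so that this surjectivity persists, until the preimage of each co-core is a connected surface. By Theorem~\ref{low}(1) we can then straighten $f$ over each $2$--handle. We are left with a map $M_1\to X_1$, with $M_1$ connected, that is onto on fundamental groups and is a simple branched cover on the boundary.

The boundary $\partial X_1$ contains a parallel copy of the co-core of a $2$--handle, and the cover over this disk is connected. So the meridians of the branch link $L\subset\partial X_1$ generate a transitive subgroup of $S_d$.

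\smallskip
\noindent\emph{The $1$--handles.} We first arrange that the cover over each belt sphere is connected. Choose a small disk in the sphere that misses $L$. Join it to $L$ by disjoint arcs so that the corresponding meridians generate a transitive subgroup. Dragging $L$ along these arcs and through the disk makes the cover over the disk connected, and hence also the cover over the sphere. We do this for each belt sphere in turn. Rather than moving $L$, we move the handle decomposition of $X_1$ by the inverse isotopy.

Now put $f$ in product position, and let $C_1,\ldots,C_r$ be the preimages of the co-cores. Each $\partial C_i$ is connected. We make the $C_i$ and $M_0$ connected by Stallings' folding argument \cite{Stallings}. Let $\mathcal G$ be the graph with a vertex for each component of $M_0$ and an edge for each component of each $C_i$. The edge is labeled $i$ and is directed by the core of the $i$th handle. The labels define a map from $\mathcal G$ to the wedge of $r$ circles onto which $X_1$ retracts. The homomorphism $\pi_1(M_1)\to\pi_1(X_1)$ factors through $\pi_1(\mathcal G)$, so this map of graphs is onto on fundamental groups.

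Suppose two edges with the same label have the same initial vertex or the same terminal vertex. Then the corresponding components of $C_i$ can be joined, from the same side, by a path in $M_0$. Since $X_0$ is a ball, Lemma~\ref{tube} applies, and it reduces the number of edges. After finitely many such moves, the map from $\mathcal G$ to the wedge of circles is locally injective. It then takes reduced loops to reduced words. As it is onto on fundamental groups, each generator is represented by a single edge that is a loop at the base vertex. By local injectivity there are no other edges at that vertex, and $\mathcal G$ is connected. So $\mathcal G$ has one vertex and $r$ edges.

Thus $M_0$ and all the $C_i$ are connected. By Theorem~\ref{low}(3) we can straighten $f$ over each $1$--handle.

\smallskip
\noindent\emph{The $0$--handle.} The map $f$ is now a simple branched cover over the closure $V$ of $X-X_0$. Let $b\co\partial M_0\to\partial X_0=S^3$ be its restriction. The manifold $\partial M_0$ is connected. If $r>0$, this is because the cover over a foot of a $1$--handle is connected. If $r=0$, it follows from the transitivity noted above.

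By Lemma~\ref{bounds}, $b$ bounds a simple branched cover of $B^4$. By Lemma~\ref{extend}, it extends to a simple branched cover $M_0\to X_0$, which is allowed to be nodal when $d=4$. Since $X_0$ is a ball, this extension is homotopic to $f|_{M_0}$ relative to the boundary.
\end{proof}

\section{Surface bundles}

To apply Theorem~\ref{deform} we need maps from surface bundles. We get them by trading the critical points in Corollary~\ref{achiral} for genus in the base. Exchanging Dehn twists for commutators is a familiar device, see for example \cite{EKKOS}. The point here is to do so without losing the map to $X$.

\begin{proposition}\label{dominate}
Let $X$ be a closed $4$--manifold and let $\beta\in H_2(X;\Z)$. There is a surface bundle $Z\to\Sigma$, with fiber $F$ of genus at least three, and a degree one map $f\co Z\to X$ such that $f_*[F]=\beta$ and $f_*\co\pi_1(F)\to\pi_1(X)$ is onto.
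\end{proposition}

\begin{proof}
Let $K$, $X^\circ$ and $P$ be as in Corollary~\ref{achiral}. By stretching a collar of $\partial X^\circ$ over $K\times B^3$, we get a map $\kappa\co X^\circ\to X$ that restricts on $K\times S^2$ to the projection onto $K$.

Choose a compact connected oriented surface $S$ with $\partial S=-\partial P$, and a map $u\co S\to X$ agreeing with $\kappa$ on the boundary, so that:
\begin{enumerate}
\item the map $\kappa\cup u\co P\cup S\to X$ represents $\beta$;
\item $u_*\co\pi_1(S)\to\pi_1(X)$ is onto;
\item $u$ is constant on a subsurface $Q_0\subset\mathrm{int}\,S$ of genus three with one boundary component.
\end{enumerate}
For instance, start with the mirror image of $\kappa|_P$. Take the connected sum with a singular surface representing $\beta$, with tori that map through loops generating $\pi_1(X)$, and with a genus three surface that maps to a point.

The closed manifold $X'=X^\circ\cup(S\times S^2)$ has an achiral Lefschetz fibration $\pi\co X'\to S^2$ with fiber $F=P\cup S$. Define $g\co X'\to X$ to be $\kappa$ on $X^\circ$, and to be the projection to $S$ followed by $u$ on $S\times S^2$. The image of $S\times S^2$ is $2$--dimensional, so $g$ has degree one. Its restriction to a regular fiber represents $\beta$ and is onto on fundamental groups.

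We may assume the critical values of $\pi$ are distinct, and we choose disjoint disks around them. Consider one such disk $D$. Its vanishing cycle $c$ lies in $P$, and so misses $Q_0$. Join $c$ to $\partial Q_0$ by an arc, and let $Q\subset F$ be a regular neighborhood of the union of $c$, the arc, and $Q_0$. This is a connected surface of genus three. The fibration is trivial away from a neighborhood of $c$, so
\[
\pi^{-1}(D)=R\cup\bigl(\overline{F-Q}\times D\bigr),
\]
where $R\to D$ has fiber $Q$ and a single critical point. The space $R$ is homotopy equivalent to $Q$ with a disk attached along $c$, so the inclusion $Q_0\to R$ is a homotopy equivalence. Hence $g|_R$ is null-homotopic. The sets $R$ for the different disks are disjoint, so after a homotopy $g$ is constant on each of them.

The monodromy of $R$ along $\partial D$ is a Dehn twist about $c$ or its inverse. By Theorem~\ref{powell}, it is a product of commutators in the mapping class group of $Q$ relative to $\partial Q$. So there is a compact oriented surface $T$ with one boundary component and a bundle $R'\to T$ with fiber $Q$, trivialized near $\partial Q$, that agrees with $R$ over $\partial T=\partial D$. Replace $\pi^{-1}(D)$ by
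\[
R'\cup\bigl(\overline{F-Q}\times T\bigr).
\]
Doing this for every critical value produces a bundle $Z\to\Sigma$ with fiber $F$.

Let $\overline X$ be the space obtained from $X'$ by collapsing each $R$ to a point, so that $g$ factors through $\overline X$. Define $Z\to\overline X$ as follows. It is the identity away from the replaced pieces. It collapses each $R'$ to the corresponding point. On $\overline{F-Q}\times T$ it is induced by a map $T\to D$ that is the identity on the boundary. The fundamental classes of $Z$ and $X'$ have the same image in $H_4(\overline X)\cong\Z$, so the composition $f\co Z\to\overline X\to X$ has degree one. On a fiber outside the replaced pieces, $f$ agrees with $g$.
\end{proof}

\subsection{Symplectic forms}
By Thurston's construction \cite{Thurston}, a surface bundle over a surface with fiber of genus at least two is symplectic. That construction adds a large multiple of an area form on the base, and so does not control the cohomology class. We avoid this by making the bundle flat, following an idea of Kotschick and Morita \cite{KotschickMorita}.

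\begin{lemma}\label{flat}
Let $\pi\co Z\to\Sigma$ be a surface bundle over a closed surface, with fiber $F$ of genus at least two. Suppose $c\in H^2(Z;\R)$ satisfies $c^2>0$ and $c(F)>0$. Then there is a closed surface $\Sigma'$ and a degree one map $\Sigma'\to\Sigma$ with the following property. On the pulled back bundle $Z'\to\Sigma'$, the pullback $c'$ of $c$ is represented by a symplectic form that is positive on the fibers.
\end{lemma}

\begin{proof}
Since $c(F)>0$, the first step of Thurston's construction gives a closed form $\sigma$ that represents $c$ and is positive on the fibers. Its orthogonal complement to the fibers is a connection with area preserving holonomy.

Choose a disk $D\subset\Sigma$ and a smooth self-map of $\Sigma$, homotopic to the identity, that has rank at most one outside a slightly smaller disk. Pull back $Z$ and $\sigma$ by this map. We may then assume that $\sigma^2=0$, and hence that the connection is flat, on a neighborhood of the part of $Z$ lying outside $D$.

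Radial parallel transport identifies $\pi^{-1}(D)$ with $F\times D$ so that $\sigma=\omega_F+d\alpha$. Here $\omega_F$ is an area form on $F$ and $\alpha$ vanishes on the fibers. In particular, parallel transport along $\partial D$ is a Hamiltonian isotopy. By Theorem~\ref{banyaga}, its endpoint is a product of commutators in $\Ham(F)$. So there is a compact oriented surface $T$ with one boundary component, and a flat bundle over $T$ with holonomy in $\Ham(F)$, that agrees with our flat bundle near $\partial T=\partial D$. The form $\omega_F$ induces a closed form $\sigma'$ on it with $(\sigma')^2=0$.

Hamiltonian isotopies to the holonomies of the generators of $\pi_1(T)$ trivialize this bundle. In the trivialization $\sigma'=\omega_F+d\alpha'$, with $\alpha'$ vanishing on the fibers. Over the boundary circle, the two trivializations differ by a loop in $\Ham(F)$. This loop is contractible, so we can change the second trivialization over a collar to make them agree. After the change, $\sigma'$ still has the stated form.

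Let $\Sigma'$ be the result of replacing $D$ by $T$. Map it to $\Sigma$ by the identity outside $T$ and by a map $T\to D$ that is the identity near the boundary. The pulled back bundle $\pi'\co Z'\to\Sigma'$ is obtained by replacing $F\times D$ with $F\times T$. So $\sigma$ and $\sigma'$ fit together to give a closed form $\sigma_0$ on $Z'$ that is positive on the fibers and satisfies $\sigma_0^2=0$.

The pullback of $\sigma$ to $Z'$ represents $c'$. It agrees with $\sigma_0$ outside $F\times T$, and on $F\times T$ the difference is $d\theta$ for a $1$--form $\theta$ that vanishes on the fibers. Near $F\times\partial T$ the form $\theta$ is closed, and so it is pulled back from the base there. It follows that
\[
[\sigma_0]=c'-t\,[\pi'^*\mu]
\]
for some $t\in\R$, where $\mu$ is an area form on $\Sigma'$ of total area one. Squaring gives $0=c^2-2t\,c(F)$, so $t>0$. The closed form $\omega=\sigma_0+t\,\pi'^*\mu$ represents $c'$ and is positive on the fibers. Finally, $\omega^2=2t\,\sigma_0\wedge\pi'^*\mu>0$.
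\end{proof}

\subsection{Constructing the covers}
It remains to adjust the degree and apply Theorem~\ref{deform}.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $Z_1\to\Sigma_1$ and $f_1\co Z_1\to X$ be given by Proposition~\ref{dominate}, for any $\beta$. Choose a closed connected oriented surface $\Sigma$ of genus at least two and a smooth map $\Sigma\to\Sigma_1$ of degree $d$. Let $Z\to\Sigma$ be the pulled back bundle. The composition $f\co Z\to Z_1\to X$ has degree $d$. It is onto on fundamental groups, because its restriction to a fiber is. By Theorem~\ref{deform}, $f$ is homotopic to a $d$--fold simple branched cover $p$ with embedded branch surface. The manifold $Z$ is aspherical because its base and fiber are, and it is symplectic by \cite{Thurston}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{class}]
Since $a\neq0$, there is a class $\beta\in H_2(X;\Z)$ with $a(\beta)>0$. Build $f\co Z\to X$ as in the previous proof, using this $\beta$. The class $c=f^*a$ satisfies $c^2=d\,a^2>0$ and $c(F)=a(\beta)>0$. Let $Z'\to\Sigma'$ be given by Lemma~\ref{flat}. The genus of $\Sigma'$ is at least that of $\Sigma$.

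The composition $f'\co Z'\to Z\to X$ has degree $d$ and is onto on fundamental groups. The class $f'^*a$ is represented by a symplectic form that is positive on the fibers. Theorem~\ref{deform} gives a branched cover $p$ homotopic to $f'$, and $p^*a=f'^*a$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{allsmooth}]
Let $f\co Z\to X$ be as in the proof of Theorem~\ref{main}, and let $h\co X\to X'$ be a homotopy equivalence. If $X'$ is oriented so that $h$ has degree one, then $h\circ f$ has degree $d$ and is onto on fundamental groups. So Theorem~\ref{deform} applies to it.
\end{proof}

\end{document}
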